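\documentclass[a4paper,twoside,11pt,reqno]{article}

\usepackage[plain]{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}[thm]{Main Theorem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheoremstyle{sectstyle}{6pt}{6pt}{}{}{\bfseries}{}{5pt}{}
\theoremstyle{sectstyle}
\newtheorem{sect}[thm]{}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
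\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\title{Geometric Fundamental Groups of Projective Curves\\ with a Supersingular Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{quotation}
\noindent \small {\bf Abstract.}
We show that a smooth projective curve of genus at least $2$ over $\bar{\F}_p$ is determined by its geometric fundamental group, provided the Jacobian of one of its \'{e}tale covers has a supersingular factor.
Moreover, every isomorphism between such groups comes from an isomorphism of schemes.
This settles a conjecture of Tamagawa for these curves.
\end{quotation}

\section{Introduction}

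\noindent {\bf Background.}
Let $X$ be a smooth projective curve of genus $g\geq 2$ over an algebraically closed field.
In characteristic $0$, the \'{e}tale fundamental group $\pi_1(X)$ depends only on $g$.
In characteristic $p$, it varies with the moduli of $X$.
Tamagawa conjectured that a hyperbolic curve over $\bar{\F}_p$ is even determined as a scheme by its fundamental group, with no Galois action given (cf.~\cite{Tam02}).

For affine curves of genus $0$, this was proven by Tamagawa himself, first for the full and then for the tame fundamental group (see \cite{Tam99} and \cite{Tam03}).
Sarashina treated once-punctured elliptic curves in odd characteristic in \cite{Sar20}.
These proofs read off the position of the cusps from ramified covers.
For projective curves, the main result is a finiteness theorem:
extending work of Raynaud \cite{Ray02} and of Pop and Sa\"{i}di \cite{PS03}, Tamagawa showed in \cite{Tam04} that only finitely many curves of genus $\geq 2$ over $\bar{\F}_p$ share a given fundamental group.

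\bigskip
\noindent {\bf Curves with a supersingular factor.}
We say that $X$ has a \emph{virtual supersingular factor} if the Jacobian of some connected finite \'{e}tale cover of $X$ contains a supersingular elliptic curve.
For these curves we prove Tamagawa's conjecture in a strong form, which describes all isomorphisms (see Thm.~\ref{thm: isom} and Cor.~\ref{cor: any field}, below):

\begin{mainthm}\label{mainthm}
Let $X/\bar{\F}_p$ be a smooth projective connected curve of genus $\geq 2$ with a virtual supersingular factor.
\begin{enumerate}
\item For every smooth projective connected curve $Y/\bar{\F}_p$, the natural map
\begin{equation*}
 \Isom(X,Y)\longrightarrow \Isom(\pi_1(X),\pi_1(Y))/\Inn(\pi_1(Y))
\end{equation*}
is bijective, where the source is the set of isomorphisms of schemes.
\item Let $Y$ be a smooth projective connected curve over an arbitrary algebraically closed field $K$ with $\pi_1(Y)\cong\pi_1(X)$.
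Then $Y$ is the base change of $X$ along an embedding $\bar{\F}_p\hookrightarrow K$.
\end{enumerate}
\end{mainthm}

In particular, $\Out(\pi_1(X))$ is the automorphism group of the scheme $X$.
It contains the absolute Galois group of a finite field of definition with finite index.

The hypothesis holds for all supersingular curves and, more generally, for all ramified covers of supersingular elliptic curves.
Thus the theorem applies to non-isotrivial families in every genus $\geq 2$ and every characteristic $p$.
Every curve of genus $\geq 2$ has a cover of degree at most $2$ to which it applies: pull back a supersingular double cover of $\mathbb{P}^1$.
Bogomolov and Tschinkel conjecture that every curve of genus $\geq 2$ over $\bar{\F}_p$ has an \'{e}tale cover dominating any given curve, and they prove this for hyperelliptic curves, at least for $p\geq 5$ (see \cite{BT02}).
By Thm.~\ref{mainthm}, their conjecture implies Tamagawa's for all projective curves over $\bar{\F}_p$.
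We do not know whether every curve has a virtual supersingular factor, so we do not obtain Tamagawa's conjecture in general.

\bigskip
\noindent {\bf The reconstruction of Frobenius.}
Over finite fields, Grothendieck's anabelian conjecture is known by work of Tamagawa \cite{Tam97} and Mochizuki \cite{Moc07}.
Sa\"{i}di and Tamagawa showed that one may ignore finitely many primes in it (cf.~Thm.~\ref{thm: ST}).
Given $\pi_1(X)\cong\pi_1(Y)$, it is therefore enough to show that powers of the Frobenius elements of $X$ and $Y$ commute (cf.~Lem.~\ref{lem: criterion}).
A statement of this type was obtained by Bogomolov, Korotiaev and Tschinkel in \cite{BKT10} for isomorphisms between the groups of points of two Jacobians that respect the curves.
From there we take the idea of combining Boxall's theorem on torsion points with the structure of compact subgroups of $\prod_\ell\GL_n(\Z_\ell)$.

However, $\pi_1(X)$ does not directly provide a subvariety of the Jacobian.
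As in the work of Raynaud and Tamagawa, the available geometry is Raynaud's theta divisor $\Theta$, and the group only tells us whether \emph{some} multiple $p^iz$ of a torsion point $z$ lies on $\Theta$.
Since $i$ is unbounded, this is not an algebraic condition.
On a supersingular elliptic curve $E$, multiplication by a power of $p$ is a Frobenius endomorphism, and Frobenius preserves $\Theta$.
So we consider points $x+e$ of $\Theta$ with $x$ of $\ell$-power order and $e\in E$.
For these, the unknown exponent can be moved from $e$ to $x$.
We then eliminate $e$ and are left with an algebraic relation between points of $\ell$-power order (cf.~Prop.~\ref{prop: limit}).
This requires control over the components of $\Theta$, which we gain on suitable cyclic covers (cf.~Prop.~\ref{prop: good}).

We use this relation twice.
First, it gives the commutation on Tate modules (cf.~Prop.~\ref{prop: commute}).
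Second, it shows that an automorphism acting trivially on the Tate module of $X$ acts on the Tate modules of covers by quasi-isogenies of finite order (cf.~Prop.~\ref{prop: kernel}).
This lets us change the prime $\ell$ while climbing a solvable tower of covers.

\bigskip
\noindent {\bf Notation.}
Throughout, $k=\bar{\F}_p$, the letter $\ell$ denotes a prime $\neq p$, and $\Sigma$ is the set of primes not dividing $2p$.
Unless stated otherwise, abelian varieties are over $k$, and a curve is a smooth projective connected curve of genus $\geq 2$ over $k$.
For a curve $X$, we write $J_X=\mathrm{Pic}^0_X$ and $\Pi_X=\pi_1(X)$, and $\Delta_X$ is the maximal pro-$\Sigma$ quotient of $\Pi_X$.
An open subgroup $U\leq\Pi_X$ corresponds to a cover $X_U$ with Jacobian $J_U$.
As $\Pi_X$ is finitely generated, its characteristic open subgroups are cofinal and $\Aut(\Pi_X)$ is profinite.

For an abelian variety $A$, let $A_{p'}\subseteq A(k)$ be the group of points of order prime to $p$.
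Set $TA=\prod_{\ell}T_\ell A$ and $VA=TA\otimes\Q$.
For a non-empty finite set $S$ of primes $\neq p$, set $T_SA=\prod_{\ell\in S}T_\ell A$, $V_SA=T_SA\otimes\Q$ and $A[S^\infty]=V_SA/T_SA$.
A map $VA\rightarrow VB$ is called \emph{algebraic} if it is induced by an element of $\Hom(A,B)\otimes\Q$.
An algebraic map is determined by its restriction to a single $V_\ell A$.

\section{Preliminaries}

We collect the required facts on abelian varieties and fundamental groups, and prove a lemma on pro-$\ell$ surface groups.

\subsection*{Abelian varieties.}

\begin{sect}\label{para: frobenius}
Suppose we are given finitely many abelian varieties, together with finitely many subvarieties and polarizations.
Call $q=Q^2$, with $Q$ a power of $p$, {\bf large} if the following conditions hold:
\begin{itemize}
\item The given data and all homomorphisms between the given abelian varieties are defined over $\F_q$.
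\item The $q$-Frobenius endomorphism $F$ is multiplication by $Q$ on each given supersingular elliptic curve.
\item No ratio of two eigenvalues of $F$ is a non-trivial root of unity.
\end{itemize}
After choosing models, $p^n$ is large for all sufficiently divisible $n$.
For large $q$, every abelian subvariety of a given $A$ is $F$-stable, being the image of an endomorphism.
Put
\begin{equation*}
 t:=QF^{-1}\in\GL(TA),\qquad L:=\log t\in\End(V_\ell A).
\end{equation*}
Then $t$ acts on $A_{p'}$, it is the identity on the given supersingular elliptic curves, and $t^\lambda$ is defined for $\lambda\in\hat{\Z}$.
The operator $L$ is semisimple, is skew for the Weil pairing, and has the same eigenspaces over $\bar{\Q}_\ell$ as $F$.
Eigenvalues of $F$ of slope $0$ or $1$ give eigenvalues of $t$ that are not roots of unity.
Hence $\rk L$ is at least twice the $p$-rank of $A$.

Let $\cT_S\leq\GL(V_SA)$ be the compact group of all $t^\lambda$.
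If $m\geq 1$ satisfies $t^m\equiv 1$ modulo $\ell^2$ for all $\ell\in S$, then
\begin{equation*}
 \cT_S^0:=\prod_{\ell\in S}\exp(m\Z_\ell L)
\end{equation*}
is an open subgroup of $\cT_S$.
\end{sect}

\begin{sect}\label{para: divisors}
Let $A$ be principally polarized.
A divisor $D$ on $A$ defines an endomorphism $u_D$, which is additive in $D$ and symmetric for the Rosati involution (see \cite[\S\S 6, 20, 21]{Mum70} for this paragraph).
If $D$ is effective, the eigenvalues of $u_D$ are real and $\geq 0$, and the reduced identity component of $\ker u_D$ is the largest abelian subvariety stabilizing $D$.
An effective divisor on an abelian variety is ample if and only if it is stable under no non-zero abelian subvariety.

By positivity of the Rosati involution, only finitely many symmetric endomorphisms have all their eigenvalues in a given bounded interval.
Applied to norm endomorphisms, this gives the standard fact that a polarized abelian variety has only finitely many abelian subvarieties of bounded degree.
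\end{sect}

The next lemma is due to Boxall (see \cite{Box95}).
We recall his argument.

\begin{lem}\label{lem: boxall}
Let $W$ be a closed subset of an abelian variety $A$ and $S$ a finite set of primes $\neq p$.
Then $W\cap A[S^\infty]$ is covered by finitely many cosets $w+H\subseteq W$, with $w\in A[S^\infty]$ and $H$ an abelian subvariety.
\end{lem}

\begin{proof}
We may assume that $W$ is irreducible with $W\cap A[S^\infty]$ dense, and we have to show that $W$ is a coset.
After dividing by the stabilizer, we may assume that no non-zero point stabilizes $W$.
Choose $\F_q$ such that $W$ and all points of $A[\ell^2]$, $\ell\in S$, are defined over it.
The Galois group of $\F_q$ then acts on $A[\ell^\infty]$ through its pro-$\ell$ factor.
Let $x\in W\cap A[S^\infty]$ be a point that is not $\F_q$-rational.
For some $\ell\in S$, there is an element $\rho$ of the pro-$\ell$ factor with $\rho x\neq x=\rho^\ell x$.
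On $T_\ell A$, the sum $1+\rho+\dots+\rho^{\ell-1}$ is $\ell$ times an automorphism.
So $a=\rho x-x$ has order $\ell$, and $x\in W\cap(W-a)$.
There are only finitely many of these proper closed subsets of $W$.
Thus the finite set $W(\F_q)$ is dense, and $W$ is a point.
\end{proof}

\begin{lem}\label{lem: chevalley}
\begin{enumerate}
\item The homomorphism $\hat{\Z}\rightarrow\prod_{\ell\in\Sigma}\Z_\ell^\times$, $\lambda\mapsto p^\lambda$, is injective.
\item Let $B$ be an abelian variety of positive $p$-rank.
Then $\lambda\in\hat{\Z}$ is determined by the action of $t^\lambda$ on $VB$.
If this action is algebraic, then $\lambda\in\Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K$ be a number field and $\Gamma=\mathcal{O}_K[1/p]^\times$.
By Chevalley's theorem \cite[Thm.~1]{Che51}, every subgroup of finite index in $\Gamma$ contains a congruence subgroup of level prime to $2p$.
So $\Gamma\otimes\hat{\Z}$ embeds into $\prod_{v\nmid 2p}\mathcal{O}_v^\times$.
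For $K=\Q$, this gives (i).

For (ii), suppose $t^\lambda=w\in\End(B)\otimes\Q$.
Then $w$ lies in $\Q_\ell[t]$, hence in $\Q[t]$.
Project to a factor $K$ of $\Q[t]$ in which $t$ is not a root of unity.
The images of $t$ and $w$ lie in $\Gamma$, and $w=t^\lambda$ holds in $\Gamma\otimes\hat{\Z}$.
Choose $\nu\colon\Gamma\rightarrow\Z$ with $\nu(t)\neq 0$.
Then $\lambda\nu(t)=\nu(w)$ in $\hat{\Z}$.
This forces $\lambda\in\Z$, and $\lambda=0$ if $w=1$.
\end{proof}

\subsection*{Raynaud's theta divisor.}
Let $X$ be a curve of genus $g$, with $J=J_X$ and $\Pi=\Pi_X$.

\begin{sect}\label{para: characters}
We identify $\Hom(\Pi,k^\times)$ with $J_{p'}$ by sending $\chi$ to the line bundle $\mathcal{L}_\chi=k(\chi)\otimes_k\mathcal{O}_X$.
Restriction to an open subgroup corresponds to pullback of line bundles.
An isomorphism $\varphi\colon\Pi_X\rightarrow\Pi_Y$ induces $\chi\mapsto\chi\circ\varphi^{-1}$, and hence an isomorphism $TJ_X\rightarrow TJ_Y$.
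In particular, $X$ and $Y$ have the same genus.
Since $X$ is a $K(\pi,1)$, the Weil pairing is a cup product in the cohomology of $\Pi$.
So $\Aut(\Pi)$ acts on $V_\ell J$ by symplectic similitudes.

A model of $X$ over $\F_q$ defines a Frobenius element $\sigma_X\in\Out(\Pi)$.
The Galois action on $J_{p'}$ also involves the action on the values of a character.
Therefore $\sigma_X$ acts on $TJ$ as $q^{-1}F=Q^{-1}t^{-1}$.
\end{sect}

\begin{sect}\label{para: theta}
Let $\mathrm{Fr}$ be the absolute Frobenius of $X$ and $B_X=\mathrm{Fr}_*\mathcal{O}_X/\mathcal{O}_X$.
By \cite[\S 4.1]{Ray82}, the line bundles $\mathcal{L}$ of degree $0$ with $\mathrm{H}^0(X,B_X\otimes\mathcal{L})\neq 0$ form the support of an effective divisor $\Theta_X$ on $J$.
Its class is $p-1$ times the principal polarization, i.e., $u_{\Theta_X}=p-1$.
Set
\begin{equation*}
 Z_X:=\{z\in J_{p'}~\vert~p^iz\in\Theta_X\text{ for some }i\geq 0\}.
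\end{equation*}
\end{sect}

The following observation underlies the work of Raynaud and Tamagawa.

\begin{lem}\label{lem: Z}
Every isomorphism $\Pi_X\rightarrow\Pi_Y$ maps $Z_X$ onto $Z_Y$.
\end{lem}

\begin{proof}
Let $\mathcal{L}=\mathcal{L}_\chi$.
The exact sequence $0\rightarrow\mathcal{L}\rightarrow\mathrm{Fr}_*\mathcal{L}^p\rightarrow B_X\otimes\mathcal{L}\rightarrow 0$ shows that $\mathrm{Fr}\colon\mathrm{H}^1(X,\mathcal{L})\rightarrow\mathrm{H}^1(X,\mathcal{L}^p)$ is bijective if and only if $\chi\notin\Theta_X$.
Suppose $\chi$ takes values in $\F_{p^n}$.
By Artin--Schreier theory, $\dim_k\mathrm{H}^1(\Pi,k(\chi))$ is the stable rank of $\mathrm{Fr}^n$ on $\mathrm{H}^1(X,\mathcal{L})$.
So $\chi\in Z_X$ if and only if $\dim_k\mathrm{H}^1(\Pi,k(\chi))<\dim_k\mathrm{H}^1(X,\mathcal{L})$.
The right hand side is $g$ for trivial $\chi$ and $g-1$ otherwise.
\end{proof}

\subsection*{Curves over finite fields.}
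For a model $X_0/\F_q$ of $X$, let $\pi_1^{(\Sigma)}(X_0)$ be the quotient of $\pi_1(X_0)$ by the kernel of $\Pi_X\rightarrow\Delta_X$.
The group $\Delta_X$ has trivial centre (cf.~\cite[\S 1]{Tam97}), so
\begin{equation}\label{eq: fibre product}
 \pi_1^{(\Sigma)}(X_0)=\Aut(\Delta_X)\times_{\Out(\Delta_X)}\Gal(k/\F_q).
\end{equation}
The main theorem of \cite{ST18} applies to every cofinite set of primes.
For our $\Sigma$ it reads:

\begin{thm}[Sa\"{i}di--Tamagawa]\label{thm: ST}
Let $X_0$ and $Y_0$ be smooth projective geometrically connected curves of genus $\geq 2$ over finite fields of characteristic $p$.
Every isomorphism $\pi_1^{(\Sigma)}(X_0)\rightarrow\pi_1^{(\Sigma)}(Y_0)$ is induced by an isomorphism between the corresponding pro-\'{e}tale covers, lying over an isomorphism of schemes $X_0\rightarrow Y_0$.
\end{thm}

\subsection*{Automorphisms of pro-$\boldsymbol{\ell}$ surface groups.}

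\begin{lem}\label{lem: surface group}
Let $P$ be the pro-$\ell$ completion of the fundamental group of a closed orientable surface of genus $g\geq 2$, and let $\gamma\in\Aut(P)$ act trivially on $H=P^{\rm ab}$.
Suppose $\gamma$ has finite order on $\mathrm{H}_1(P',\Q_\ell)$ for every open subgroup $P'\supseteq[P,P]$.
Then there is an inner automorphism whose composition with $\gamma$ acts trivially on all these spaces.
\end{lem}

\begin{proof}
Let $n=2g$ and $\Lambda=\Z_\ell[[H]]$, with augmentation ideal $I$.
The automorphism $\gamma$ acts $\Lambda$-linearly on $M=[P,P]^{\rm ab}$.
Fox calculus for the standard presentation gives exact sequences
\begin{equation}\label{eq: fox}
 0\rightarrow K\rightarrow\Lambda^n\rightarrow I\rightarrow 0,\qquad
 0\rightarrow\Lambda r\rightarrow K\rightarrow M\rightarrow 0,
\end{equation}
where the entries of $r\in\Lambda^n$ generate $I$.
So $M$ is locally free of rank $n-2$ outside the zero locus of $I$.
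In this proof, a character means a character $\chi\colon H\rightarrow\bar{\Q}_\ell^\times$ of finite order.
The space $\mathrm{H}_1(P',\bar{\Q}_\ell)$ is the direct sum of $H\otimes\bar{\Q}_\ell$ and of the fibres $M_\chi$ at the non-trivial characters of $P/P'$.
Thus $\gamma$ has finite order on each such fibre.
It suffices to find $h\in H$ such that $\gamma$ acts on every $M_\chi$, $\chi\neq 1$, as $\chi(h)$.

We first show that the generic eigenvalues of $\gamma$ on $M$ lie in $H$.
The action of $\gamma$ on the Alexander module $\Lambda^n/\Lambda r$ lifts to a matrix congruent to $1$ modulo $I$.
Hence the characteristic polynomial of $\gamma$ on $M$ lies in $\Lambda[T]$ and is congruent to $(T-1)^{n-2}$ modulo $I$.
At any character, its roots are therefore roots of unity of $\ell$-power order.
Put $f_m=\tr(\gamma^m\vert M)\in\Lambda$.
For a finite quotient $\bar{H}$ of $H$, Fourier inversion shows that the coefficients of $f_1$ in $\Z_\ell[\bar{H}]$ lie in $\Z[\boldsymbol{\mu}_{\ell^\infty},1/\ell]\cap\Z_\ell=\Z$.
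By Parseval's identity, the sum of their squares is at most $(n-2)^2$.
As this bound is independent of $\bar{H}$, we get a finite sum $f_1=\sum_hc_hh$ with $c_h\in\Z$.

For $m$ prime to $\ell$, the Galois automorphism $\zeta\mapsto\zeta^m$ sends $\chi(f_1)$ to $\chi(f_m)$.
So $f_m=\sum_hc_hh^m$.
In terms of the generic eigenvalues $\lambda_i$, we obtain
\begin{equation*}
 \sum_i\lambda_i\cdot(\lambda_i^\ell)^j=\sum_hc_hh\cdot(h^\ell)^j\qquad\text{for all }j\geq 0.
\end{equation*}
All $\lambda_i$ and $h$ are congruent to $1$ modulo a prime above $I$, whose residue characteristic is $0$.
Thus distinct elements among them have distinct $\ell$-th powers.
By Vandermonde's determinant, each $\lambda_i$ lies in $H$.

Let $h_1,\dots,h_s\in H$ be the distinct eigenvalues.
The non-trivial characters are Zariski dense in $\mathrm{Spec}\,\Lambda$, and $\gamma$ is semisimple at each of them.
So $\prod_i(\gamma-h_i)$ vanishes generically, and
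\begin{equation*}
 \varepsilon:=\prod_{i>1}\frac{\gamma-h_i}{h_1-h_i}
\end{equation*}
is the projector onto the generic $h_1$-eigenspace.
Let $R=\Lambda_I$, a regular local $\Q$-algebra of dimension $n\geq 4$ with maximal ideal $\mathfrak{m}$.
We claim that $\varepsilon\in\End(M_R)$.
By \eqref{eq: fox}, $M_R$ has depth $\geq 2$ and is therefore reflexive.
So it is enough to check the claim at each prime $\mathfrak{p}\subset R$ of height $1$.

Let $\mathcal{I}$ be the set of $i>1$ with $h_i-h_1\in\mathfrak{p}$, which we may assume to be non-empty.
If $z\in H$ is not an $\ell$-th power and $0\neq a\in\Z_\ell$, then $z^a-1$ generates the prime ideal $(z-1)$ of $R$.
Hence $\mathfrak{p}=(z-1)$ for such a $z$, and each $h_i/h_1$ with $i\in\mathcal{I}$ has the form $z^a$.
Set $\rho=\prod_{i>1,\,i\notin\mathcal{I}}(\gamma-h_i)$.
By semisimplicity, $(\gamma-h_1)\rho$ vanishes on $M_\chi$ for every $\chi\neq 1$ with $\chi(z)=1$.
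These characters are dense in the zero locus of $z-1$, so $(\gamma-h_1)\rho\in\mathfrak{p}\End(M_\mathfrak{p})$.
It follows that $(\gamma-h_i)\rho/(h_1-h_i)\in\End(M_\mathfrak{p})$ for $i\in\mathcal{I}$.
The product of these endomorphisms is $\varepsilon$ times a unit of $R_\mathfrak{p}$, which proves the claim.

Finally, $\Ext_R^1(K_R,R)=\Ext_R^3(R/\mathfrak{m},R)=0$ and $\Ext_R^1(\mathfrak{m},R)=\Ext_R^2(R/\mathfrak{m},R)=0$.
So $\varepsilon$ lifts to an endomorphism of $K_R$, which extends to an endomorphism $\tilde{\varepsilon}$ of $R^n$.
On the quotient $\mathfrak{m}$, the map $\tilde{\varepsilon}$ is multiplication by some $c\in R$.
As $R^n/\mathfrak{m}R^n\cong\mathfrak{m}/\mathfrak{m}^2$, we get $\tilde{\varepsilon}\equiv c$ modulo $\mathfrak{m}$.
Thus $0$ and $1$ cannot both be eigenvalues of $\tilde{\varepsilon}$.
Hence $\varepsilon=1$ and $s=1$, and $h=h_1$ has the required property.
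\end{proof}

\section{The theta divisor along a supersingular elliptic curve}

In this section, we turn the invariance of the set $Z_X$ into linear algebra on Tate modules.

\subsection*{Covers with ample theta components.}
Let $X$ be a curve of genus $g$ with Jacobian $J$.
A point $\chi\in J$ of order $\ell$ defines a cyclic \'{e}tale cover $\pi\colon X_\chi\rightarrow X$, and $\langle\chi\rangle$ is the kernel of $\pi^*$ on $J$.

\begin{defin}\label{def: good}
We call $\chi$ \emph{good} if every irreducible component of $\Theta_{X_\chi}$ is ample or stable under translation by $\pi^*J$.
\end{defin}

\begin{prop}\label{prop: good}
The proportion of good points among the points of order $\ell$ tends to $1$ as $\ell\rightarrow\infty$.
\end{prop}

\begin{proof}
Assume $\ell$ is large; in particular, $\ell$ is odd and exceeds $d:=2g(p-1)$.
Let $A$ be the Jacobian of $X_\chi$ and $G\cong\Z/\ell$ the group of the cover.
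Let $D$ be the sum of a $G$-orbit of components of $\Theta_{X_\chi}$.
Then $u=u_D$ commutes with $G$.
Its eigenvalues lie in $[0,p-1]$, because $D$ and $\Theta_{X_\chi}-D$ are effective.

We first show that $D$ is irreducible, unless $\chi$ belongs to a set of $O(\ell^2)$ exceptions.
Suppose $D$ has $\ell$ components and let $D'$ be one of them.
As $\dim A\leq\ell g$, the degree of $D'$ on $X_\chi\subset A$ satisfies
\begin{equation*}
 0<\tfrac12\tr(u_{D'})=\tfrac{1}{2\ell}\tr(u)\leq g(p-1).
\end{equation*}
The system $\vert 2D'\vert$ has no base points, so $X_\chi$ carries a non-constant function $f$ of degree $\leq d$.
We now use a gonality argument as in \cite{Tam04}.
The conjugates of $f$ generate the function field of a smooth projective curve $C$, whose genus is a priori arbitrary.
At most $1+\log_2d$ conjugates are needed for this.
By the Castelnuovo--Severi inequality, the genus $g_C$ is bounded in terms of $d$.
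The map $X_\chi\rightarrow C$ is equivariant of degree $\leq d<\ell$, so $G$ has no fixed point on $C$.
Hence $\ell$ divides $g_C-1$, which gives $g_C=1$ for large $\ell$.
Thus $\chi$ is pulled back along the map $X\rightarrow C/G$ of degree $\leq d$.
So $\chi$ lies on one of the finitely many elliptic curves of degree $\leq d$ in $J$.

Next, $u$ preserves $\pi^*J$ and so induces a symmetric element $u_0\in\ell^{-1}\End(J)$.
We claim that $u_0\in\End(J)$.
It preserves the lattice $T_+=(\pi^*)^{-1}(T_\ell A)$ in $V_\ell J$ and, being self-adjoint, also the dual lattice $T_-$.
We have $T_-\subset T_\ell J\subset T_+$, each step of index $\ell$.
The Weil pairing makes $T_+/T_-$ a symplectic plane over $\F_\ell$.
A self-adjoint endomorphism of such a plane satisfies $\langle u_0a,a\rangle=0$, so it preserves every line.
Thus $u_0$ preserves $T_\ell J$, and the claim follows.

Moreover, $u_0$ preserves $T_+/T_\ell J=\langle\chi\rangle$.
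By \ref{para: divisors}, $u_0$ belongs to a finite subset of $\End(J)$ that depends neither on $\ell$ nor on $\chi$.
For large $\ell$, the non-scalar elements of this set are non-scalar on $J[\ell]$, and together they have $O(\ell^{2g-1})$ eigenvectors.
Excluding these values of $\chi$ as well, we get that $u_0$ is an integer $n$ with $0\leq n\leq p-1$.

If $n=0$, then $D$ is stable under $\pi^*J$.
Suppose $n>0$ and $D$ is not ample.
Then $\ker u\cap A[\ell]$ is non-zero, so it contains a non-zero $G$-invariant point $a$.
A line bundle whose class is $G$-invariant descends to $X$, since $\mathrm{H}^2(G,k^\times)=0$.
Hence $a\in\pi^*J$ and $0=ua=na$.
This contradicts $0<n<\ell$.
\end{proof}

\subsection*{Eliminating the supersingular coordinate.}

\begin{sect}\label{para: setting}
For the rest of this section, fix a supersingular elliptic curve $E$.
For $j=1,2$, fix an abelian variety $A_j$ of $p$-rank $\geq 2$, a non-zero homomorphism $\iota_j\colon E\rightarrow A_j$ with image $E_j$, and an ample effective divisor $\Theta_j$ on $A_j$.
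Assume that every component of $\Theta_j$ is ample or stable under $E_j$.
Set
\begin{equation*}
 Z_j=\{z\in A_{j,p'}~\vert~p^iz\in\Theta_j\text{ for some }i\geq 0\}.
\end{equation*}
Fix a large $q=Q^2$, say with $Q=p^a$, and put
\begin{equation*}
 D_1=\Theta_1,\qquad D_2=\bigcup_{0\leq i<a}[p^i]^{-1}(\Theta_2).
\end{equation*}
Again, every component of $D_j$ is ample or stable under $E_j$.
If $z\in Z_2$, then $Q^iz\in D_2$ for some $i$.
As $F$ permutes $D_2(k)$, we get
\begin{equation}\label{eq: t moves}
 z\in Z_2\quad\Longrightarrow\quad t^iz\in D_2\ \text{ for some }i\geq 0.
\end{equation}
\end{sect}

\begin{lem}\label{lem: elimination}
There is a finite set $\cU$ of quasi-isogenies $u\colon A_1\rightarrow A_2$ with $u\iota_1=\iota_2$ that has the following property.
For every finite set $S$ of primes $\neq p$, there are an integer $n\geq 1$ with $n\,\cU\subset\Hom(A_1,A_2)$ and finite sets $\cB_j$ of abelian subvarieties $E_j\subseteq B\subsetneq A_j$ such that, whenever $x_j\in A_j[S^\infty]$ and $e\in E(k)$ satisfy
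\begin{equation*}
 x_j+\iota_j(e)\in D_j\quad\text{and}\quad nx_j\notin\bigcup_{B\in\cB_j}B\qquad\text{for }j=1,2,
\end{equation*}
we have $nx_2=(nu)(x_1)$ for some $u\in\cU$.
\end{lem}

\begin{proof}
Let $E_{12}\subset A_1\times A_2$ be the image of $(\iota_1,\iota_2)$.
Consider the closed subset
\begin{equation*}
 W=(D_1\times D_2)+E_{12}.
\end{equation*}
Call an abelian subvariety $H\supseteq E_{12}$ \emph{dominant} if some coset $w+H$ lies in $W$ and $H$ surjects onto both factors.

We show that both projections of a dominant $H$ are isogenies.
Let $D_j^{\rm a}$ be the union of the ample components of $D_j$.
The coset $w+H$ is irreducible and does not lie over an $E_j$-stable component of $D_j$.
So it is contained in $(D_1^{\rm a}\times D_2^{\rm a})+E_{12}$.
Hence $(w+H)\cap(D_1^{\rm a}\times D_2^{\rm a})$ has a component $C$ of codimension $1$ in $w+H$.
Then $C$ is a component of the preimage of $D_1^{\rm a}$ in $w+H$.
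It is therefore stable under the reduced identity component $H_2$ of $H\cap(0\times A_2)$.
For dimension reasons, the image of $C$ in $A_2$ is a component of $D_2^{\rm a}$.
This ample divisor is stable under $H_2$, so $H_2=0$.
The same argument applies to the other projection.
Thus $H$ defines a quasi-isogeny $u_H$ with $u_H\iota_1=\iota_2$.

Next, there are only finitely many dominant $H$, by an argument of Bogomolov (cf.~\cite{Bog80}).
Let $Y$ be a component of the non-empty set $\bigcap_{h\in H}(W-h)$.
The reduced identity component of its stabilizer $\bigcap_{y\in Y}(Y-y)$ contains $H$ and is dominant.
It equals $H$, since all dominant subvarieties have dimension $\dim A_1$.
Fix an embedding of $A_1\times A_2$ into some $\mathbb{P}^r$.
A closed subset of total degree $\leq\delta$ is cut out by hypersurfaces of degree $\leq\delta$.
So any component of an intersection of such subsets has degree $\leq\delta^r$.
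Translations preserve degrees.
Applying this bound twice, we see that $\deg Y$ and then $\deg H$ are bounded in terms of $W$.
By \ref{para: divisors}, the set $\cU$ of all $u_H$ is finite.

Now let $S$ be given.
By Lem.~\ref{lem: boxall}, the pairs $(x_1,x_2)$ in question lie in finitely many cosets $w+H\subseteq W$ with $w$ of finite order.
As $W$ is stable under $E_{12}$, we may assume $H\supseteq E_{12}$.
Let $\cB_j$ consist of those projections of these $H$ to $A_j$ that are different from $A_j$.
Let $n$ be the product of a common denominator of $\cU$ and the orders of the points $w$.
A pair satisfying the hypotheses then lies in a coset with $H$ dominant, and the assertion holds with $u=u_H$.
\end{proof}

For given $S$, call a vector of $V_SA_j$ {\bf generic} if it lies in none of the subspaces $V_SB$ with $B\in\cB_j$.
This is an open and dense condition, and it only depends on the image of the vector in $V_S(A_j/E_j)$.

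\begin{prop}\label{prop: limit}
Every generic $\bar{v}\in T_S(A_1/E_1)$ has a lift $v\in V_SA_1$ with the following property.
Let $\alpha\colon A_{1,p'}\rightarrow A_{2,p'}$ be a group isomorphism with $\alpha(Z_1)\subseteq Z_2$, such that $\alpha\iota_1=\iota_2$ on the points of $E$ of order prime to $S$.
If $\alpha v$ is generic, then $\alpha v\in\cT_S\cdot uv$ for some $u\in\cU$.
\end{prop}

\begin{proof}
Let $N$ be the product of the primes in $S$.
Choose a lift $v_0\in T_SA_1$ of $\bar{v}$, and let $x_m^0\in A_1[N^m]$ be the class of $v_0/N^m$.
This point is rational over the extension of $\F_q$ of degree $m_0N^m$, with $m_0$ independent of $m$.
As $\Theta_1$ is ample, its pullback along $e\mapsto x_m^0+\iota_1(e)$ is either all of $E$ or an effective divisor of some degree $\delta>0$ independent of $m$.
So we find a point $e_m$ with $x_m^0+\iota_1(e_m)\in\Theta_1$ that is rational over the extension of degree $d_m=\delta!\,m_0N^m$.
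Since $F=Q$ on $E$, the point $e_m$ is killed by $Q^{d_m}-1$.
The $S$-part of this integer divides $N^{m+c}$, with $c$ independent of $m$.

Write $e_m=e_m'+e_m''$ with $e_m'\in E[S^\infty]$ and $e_m''$ of order prime to $pN$.
Then $x_m:=x_m^0+\iota_1(e_m')$ is the class of $v_m/N^m$ for some $v_m$ in the compact set $v_0+N^{-c}\iota_1(T_SE)$.
Pass to a subsequence along which $v_m$ converges, and let $v$ be the limit.
It lifts $\bar{v}$ and does not depend on $\alpha$.

Now let $\alpha$ be given.
We have $x_m+\iota_1(e_m'')\in Z_1$, so $\alpha x_m+\iota_2(e_m'')\in Z_2$.
Since $t$ is the identity on $E_2$, \eqref{eq: t moves} gives integers $i_m$ with
\begin{equation*}
 x_m+\iota_1(e_m'')\in D_1,\qquad t^{i_m}\alpha x_m+\iota_2(e_m'')\in D_2.
\end{equation*}
For $B\in\cB_1$, the images of $nv_m$ in $V_S(A_1/B)$ converge to a non-zero vector.
So $nx_m\notin B$ for large $m$.
In the same way, $nt^{i_m}\alpha x_m\notin B$ for $B\in\cB_2$ and large $m$, because $\alpha v$ is generic and $B$ is $t$-stable.
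By Lem.~\ref{lem: elimination}, there are $u_m\in\cU$ with
\begin{equation*}
 n\,(t^{i_m}\alpha v_m-u_mv_m)\in N^mT_SA_2.
\end{equation*}
Along a further subsequence, $u_m$ is constant and $t^{i_m}$ converges in $\cT_S$.
The assertion follows in the limit.
\end{proof}

We need two consequences.
The first concerns automorphisms that act at a single prime.

\begin{cor}\label{cor: lie}
Suppose the two triples $(A_j,\Theta_j,\iota_j)$ are equal.
Let $\cN\leq\GL(T_\ell A_1)$ be a closed subgroup that preserves $Z_1$ when it acts trivially on the torsion prime to $\ell$.
Then there is a subset $\Omega\subset V_\ell A_1$ with Zariski dense image in $V_\ell(A_1/E_1)$, such that $\xi v\in\Q_\ell\cdot Lv$ for all $v\in\Omega$ and $\xi\in\mathrm{Lie}(\cN)$.
\end{cor}

\begin{proof}
Take $S=\{\ell\}$, and let $\Omega$ consist of the lifts provided by Prop.~\ref{prop: limit}.
For small $s\in\Z_\ell$, we have $\exp(s\xi)\in\cN$, and $\exp(s\xi)v$ is generic.
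So this vector lies in $\cT_S\,\cU v$, which is a finite disjoint union of compact $\cT_S^0$-orbits.
Hence $\exp(s\xi)v\in\cT_S^0v$ for all sufficiently small $s$.
The tangent space of this orbit at $v$ is $\Q_\ell\cdot Lv$.
\end{proof}

The second concerns isomorphisms that are the identity on all of $E$.

\begin{cor}\label{cor: algebraic}
Let $\alpha\colon A_{1,p'}\rightarrow A_{2,p'}$ be a group isomorphism with $\alpha(Z_1)\subseteq Z_2$ and $\alpha\iota_1=\iota_2$ on $E(k)$.
Then there are $\lambda\in\hat{\Z}$ and $u\in\cU$ such that $\alpha=t^\lambda u$ as maps $V(A_1/E_1)\rightarrow V(A_2/E_2)$.
\end{cor}

\begin{proof}
The set $\cU$ does not depend on $S$, and $\hat{\Z}\times\cU$ is compact.
So it suffices to find such a pair on $V_S(A_1/E_1)$ for each finite $S$.
By Prop.~\ref{prop: limit}, the finitely many closed sets
\begin{equation*}
 \{\bar{v}~\vert~\alpha\bar{v}\in\tau\cT_S^0\,u\bar{v}\},\qquad\tau\in\cT_S/\cT_S^0,\quad u\in\cU,
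\end{equation*}
cover a dense open subset of $T_S(A_1/E_1)$.
So one of them has non-empty interior.
For this one, put $\beta=(\tau u)^{-1}\alpha$ and fix $\ell\in S$.
Recall that $u$ commutes with $t$.
On a non-empty open subset of $V_\ell(A_1/E_1)$, we thus have
\begin{equation*}
 \beta\bar{v}=\exp(\mu(\bar{v})L)\,\bar{v},\qquad\mu(\bar{v})\in m\Z_\ell,
\end{equation*}
with $m$ as in \ref{para: frobenius}.
Choose a non-zero linear form $f$ over a finite extension of $\Q_\ell$ with $f\circ L=\nu f$ and $\nu\neq 0$.
Shrink the open set so that $f$ has no zero on it.
Then $\exp(\mu(\bar{v})\nu)=f(\beta\bar{v})/f(\bar{v})$, so $\mu$ is locally analytic.
Differentiating the displayed equation shows that $\beta-\exp(\mu(\bar{v})L)$ has rank $\leq 1$.
Hence $\exp(\mu L)-\exp(\mu'L)$ has rank $\leq 2$ for any two values $\mu,\mu'$.
For $\mu\neq\mu'$, however, this rank equals $\rk L\geq 4$.
So $\mu$ is constant.
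As this holds for every $\ell\in S$, we get $\beta\in\cT_S^0$.
\end{proof}

\section{Isomorphisms of geometric fundamental groups}

We now prove Thm.~\ref{mainthm}.

\subsection*{A criterion for geometricity.}
We begin by reducing the problem to a statement on Frobenius elements.

\begin{lem}\label{lem: criterion}
Let $X$ and $Y$ be curves and $\psi\colon\Delta_X\rightarrow\Delta_Y$ an isomorphism.
Regard $\sigma_Y$ as an element of $\Out(\Delta_X)$ via $\psi$.
Suppose one of the following holds:
\begin{enumerate}
\item A positive power of $\sigma_Y$ commutes with a positive power of $\sigma_X$.
\item The element $\sigma_Y$ is induced by an automorphism of the scheme $X$.
\end{enumerate}
Then, up to an inner automorphism, $\psi$ is induced by an isomorphism of schemes $X\rightarrow Y$.
\end{lem}

\begin{proof}
Replacing the Frobenius elements by powers, we may assume that both models $X_0$ and $Y_0$ are defined over $\F_q$.
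In case (i), we may also assume that $\sigma_X$ and $\sigma_Y$ commute.
We claim that $\sigma_Y^e=\sigma_X^\lambda$ for some $e\geq 1$ and $\lambda\in\hat{\Z}$.
In case (ii), this holds because $\Gal(k/\F_q)$ has finite index in the automorphism group of the scheme $X$.
In case (i), a lift of $\sigma_Y$ to $\Aut(\Delta_X)$ extends to $\pi_1^{(\Sigma)}(X_0)$ by \eqref{eq: fibre product}.
By Thm.~\ref{thm: ST}, it comes from an automorphism of the pro-\'{e}tale cover lying over an automorphism of $X_0$.
The latter has finite order.
So a power of our lift is induced by a deck transformation over $X_0$, which is the claim.

Taking determinants on $T_\ell J_X$ gives $q^{ge}=q^{g\lambda}$ in $\Z_\ell^\times$ for all $\ell\in\Sigma$, where $g$ is the common genus.
By Lem.~\ref{lem: chevalley}, $\lambda=e$.
Thus $\psi$ is compatible with the outer actions of $\Gal(k/\F_{q^e})$.
We conclude by \eqref{eq: fibre product} and Thm.~\ref{thm: ST}.
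\end{proof}

\begin{lem}\label{lem: unique}
An isomorphism of schemes between two curves is determined by the maps it induces on $\mathrm{H}^1(-,\Z_\ell)$ for $\ell\in\Sigma$.
\end{lem}

\begin{proof}
Suppose an automorphism of the scheme $X$ acts trivially on these groups.
Then it acts trivially on $\mathrm{H}^2(X,\Z_\ell)=\Z_\ell(-1)$ for all $\ell\in\Sigma$.
By Lem.~\ref{lem: chevalley}, it is $k$-linear.
In genus $\geq 2$, the $k$-linear automorphisms act faithfully on $T_\ell J_X$.
\end{proof}

\begin{sect}\label{para: special}
Call a curve {\bf special} if its Jacobian contains a supersingular elliptic curve and has $p$-rank $\geq 2$.
Every connected finite \'{e}tale cover of a special curve is special.
By \cite[Thm.~4.3.1]{Ray82}, for all large $\ell$, every curve has a cyclic \'{e}tale cover of degree $\ell$ with ordinary Prym variety.
So if $X$ has a virtual supersingular factor, then $X_U$ is special for all sufficiently small open subgroups $U\leq\Pi_X$.
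\end{sect}

\subsection*{The action on Tate modules.}
We first verify the commutation after abelianization.

\begin{prop}\label{prop: commute}
Let $X$ be a special curve and $q$ large.
There is an integer $e\geq 1$ such that, for every $\gamma\in\Aut(\Pi_X)$, the actions of $\gamma^e$ and $\sigma_X$ on $TJ_X$ commute.
\end{prop}

\begin{proof}
Let $\cG\leq\GL(TJ_X)$ be the image of $\Aut(\Pi_X)$.
Fix $\ell$, let $\cG_\ell$ be the image of $\cG$ in $\GL(T_\ell J_X)$, and let $\mathfrak{g}$ be its Lie algebra.
By \ref{para: characters}, $\mathfrak{g}$ contains $\log\sigma_X=-\log Q-L$.
We claim that $[L,\mathfrak{g}]=0$.

Let us first deduce the proposition from this.
The $\cG_\ell$-conjugates of $\log\sigma_X$ are central in $\mathfrak{g}$.
They are therefore commuting semisimple operators with the same characteristic polynomial.
So there are at most $(2g)!$ of them, where $g$ is the genus of $X$.
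With $e=((2g)!)!$, each $\gamma^e$ commutes with $L$, and hence with $F$ (cf.~\ref{para: frobenius}).
This exponent does not depend on $\ell$.

It suffices to prove the claim for a cover $X_U$.
Indeed, the stabilizer of $U$ is open in $\Aut(\Pi_X)$, and $V_\ell J_X\hookrightarrow V_\ell J_U$ is equivariant for it.
Passing to a power of $q$ only rescales $L$.
By Prop.~\ref{prop: good}, we may thus assume that $J_X$ contains a supersingular elliptic curve $E$ such that every component of $\Theta_X$ is ample or stable under $E$.

Let $\cN\unlhd\cG$ consist of the elements acting trivially on $T_rJ_X$ for all primes $r\neq p,\ell$.
Let $\mathfrak{n}\subseteq\mathfrak{g}$ be its Lie algebra, and let $\mathcal{P}$ be an $\ell$-Sylow subgroup of $\cG$.
For $r\neq p,\ell$, the image of $\mathcal{P}$ in $\GL(T_rJ_X)$ is finite.
By Jordan's theorem, it has an abelian normal subgroup whose index divides an integer $b$ depending only on $g$.
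So $[x^b,y^b]\in\cN$ for all $x,y\in\mathcal{P}$.
As the image of $\mathcal{P}$ in $\cG_\ell$ is open, this gives $[\mathfrak{g},\mathfrak{g}]\subseteq\mathfrak{n}$.
In particular, $[L,\mathfrak{g}]\subseteq\mathfrak{n}$.

Suppose the claim fails.
Extend scalars to $\bar{\Q}_\ell$, and write $V=V_\ell J_X\otimes\bar{\Q}_\ell=\bigoplus_\nu V_\nu$ for the decomposition into eigenspaces of $L$.
Since $\mathrm{ad}(L)$ is semisimple, there is a non-zero $\xi\in\mathfrak{n}\otimes\bar{\Q}_\ell$ with $[L,\xi]=\mu\xi$ and $\mu\neq 0$.
Then $\xi V_\nu\subseteq V_{\nu+\mu}$.
Put $V_E=V_\ell E\otimes\bar{\Q}_\ell\subseteq V_0$ and $V'=\xi V_E\subseteq V_\mu$.
Both $\xi$ and $L$ induce maps $V/V_E\rightarrow V/V'$.
By Lem.~\ref{lem: Z} and Cor.~\ref{cor: lie}, these maps satisfy $\xi v\wedge Lv=0$ on a Zariski dense set, hence for all $v$.
The map induced by $L$ has rank $\geq 4-2=2$.
So the map induced by $\xi$ is a scalar multiple of it, i.e., $(\xi-cL)V\subseteq V'$ for some $c$.

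As $V'$ is $L$-stable, the image of $\mu\xi=[L,\xi-cL]$ also lies in $V'\subseteq V_\mu$.
In particular, $\xi V_{-\mu}\subseteq V_0\cap V_\mu=0$.
Being a multiple of a commutator of infinitesimal similitudes, $\xi$ is skew for the Weil pairing.
Thus
\begin{equation*}
 \langle\xi v,v'\rangle=-\langle v,\xi v'\rangle=0\qquad\text{for all }v\in V,\ v'\in V_{-\mu}.
\end{equation*}
The pairing between $V_\mu$ and $V_{-\mu}$ is perfect, so $\xi=0$.
This contradiction proves the claim.
\end{proof}

\subsection*{The kernel of the action.}
Let $\cK_X$ be the kernel of $\Aut(\Pi_X)\rightarrow\GL(TJ_X)$.
To lift Prop.~\ref{prop: commute} to $\Delta_X$, we have to control this group.

\begin{prop}\label{prop: kernel}
Let $X$ be a special curve and $U\leq\Pi_X$ a characteristic open subgroup.
Then $\cK_X$ acts on $VJ_U$ through a finite group of algebraic automorphisms.
\end{prop}

\begin{proof}
Fix a supersingular elliptic curve $E\subset J_X$.
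By Prop.~\ref{prop: good}, there is a prime $\ell$ such that more than half of the points of order $\ell$ in $J_U$ are good.
For $\kappa\in\cK_X$, we can then choose $\chi_1$ such that $\chi_1$ and $\chi_2=\kappa\chi_1$ are both good.
Let $A_j$ be the Jacobian of the cover of $X_U$ defined by $\chi_j$.
Together with Raynaud's theta divisors and the pullback maps $\iota_j\colon E\rightarrow A_j$, these satisfy the assumptions of \ref{para: setting}.
There are only finitely many pairs $(\chi_1,\chi_2)$, and we fix one $q$ that is large for all of them.

The automorphism $\kappa$ maps $\ker\chi_1$ onto $\ker\chi_2$.
So it induces an isomorphism $\alpha\colon A_{1,p'}\rightarrow A_{2,p'}$, and $\alpha(Z_1)=Z_2$ by Lem.~\ref{lem: Z}.
Under the pullback maps, $\alpha$ is compatible with $\kappa$ on $J_U$ and with the identity on $J_X$.
By Cor.~\ref{cor: algebraic}, we have $\alpha=t^\lambda u$ on $V(A_1/E_1)$, where $u$ belongs to a finite set independent of $\kappa$.

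Let $f_j\colon V(J_X/E)\rightarrow V(A_j/E_j)$ be the pullback maps.
They admit algebraic left inverses, and
\begin{equation*}
 f_2=\alpha f_1=uf_1t^\lambda.
\end{equation*}
Hence $t^{-\lambda}$ acts on $V(J_X/E)$ by an algebraic map determined by $u$.
By Lem.~\ref{lem: chevalley}, $\lambda$ is an integer determined by $u$.
So $\alpha$ is algebraic on $V(A_1/E_1)$, with only finitely many possibilities.
The same then holds for $\kappa$ on $V(J_U/E_U)$, where $E_U$ is the image of $E$ in $J_U$.
Finally, $\kappa$ is the identity on $VE_U$ and preserves its orthogonal complement.
This complement is the rational Tate module of an abelian subvariety that maps isogenously onto $J_U/E_U$.
The assertion follows.
\end{proof}

\begin{cor}\label{cor: inner}
For a special curve $X$, every $\kappa\in\cK_X$ induces an inner automorphism of $\Delta_X$.
\end{cor}

\begin{proof}
Choose a sequence $\ell_0,\ell_1,\dots$ in $\Sigma$ in which every element of $\Sigma$ occurs infinitely often.
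Define characteristic open subgroups by $U_0=\Pi_X$ and $U_{i+1}=U_i^{\ell_i}[U_i,U_i]$.
Groups of odd order are solvable by \cite{FT63}, so $\Delta_X=\varprojlim_i\Pi_X/U_i$.

We show by induction that, after composition with an inner automorphism, $\kappa$ acts trivially on $TJ_{U_i}$.
Suppose $\kappa$ has this property for $i$, and put $\ell=\ell_i$.
The maximal pro-$\ell$ quotient $P$ of $U_i$ is a pro-$\ell$ surface group, and $\kappa$ acts trivially on $P^{\rm ab}$.
By Prop.~\ref{prop: kernel}, the hypothesis of Lem.~\ref{lem: surface group} is satisfied.
So after composing with conjugation by an element of $U_i$, we may assume that $\kappa$ acts trivially on $V_\ell J_{U_{i+1}}$.
The modified automorphism still lies in $\cK_X$, so it acts algebraically on $VJ_{U_{i+1}}$, again by Prop.~\ref{prop: kernel}.
Hence it acts trivially on all of $TJ_{U_{i+1}}$, completing the induction.

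The group $\Pi_X/U_i$ acts faithfully on $TJ_{U_i}$.
So an automorphism acting trivially on $TJ_{U_i}$ also acts trivially on $\Pi_X/U_i$.
Thus the original $\kappa$ is inner on every $\Pi_X/U_i$ and, by compactness, on $\Delta_X$.
\end{proof}

\subsection*{The isomorphism theorem.}
Combining Prop.~\ref{prop: commute} and Cor.~\ref{cor: inner} with our criterion, we can treat the pro-$\Sigma$ quotient of every sufficiently small open subgroup.
This is enough to recover the whole group.

\begin{thm}\label{thm: isom}
Let $X$ be a curve with a virtual supersingular factor and $Y$ any curve.
Up to an inner automorphism, every isomorphism $\varphi\colon\Pi_X\rightarrow\Pi_Y$ is induced by a unique isomorphism of schemes $X\rightarrow Y$.
\end{thm}

\begin{proof}
Uniqueness holds by Lem.~\ref{lem: unique}.
Let $U\leq\Pi_X$ be a characteristic open subgroup such that $X'=X_U$ is special, and put $Y'=Y_{\varphi(U)}$.
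Via $\varphi$, we regard $\sigma_{X'}$ and $\sigma_{Y'}$ as elements of $\Out(U)$.
By Prop.~\ref{prop: commute}, suitable positive powers of them have a commutator represented by an element of $\cK_{X'}$.
By Cor.~\ref{cor: inner}, these powers commute in $\Out(\Delta_{X'})$.
So Lem.~\ref{lem: criterion} gives an isomorphism of schemes $f_U\colon X_U\rightarrow Y_{\varphi(U)}$ inducing the same maps as $\varphi$ on $\mathrm{H}^1(-,\Z_\ell)$ for $\ell\in\Sigma$.

For $\delta\in\Pi_X/U$, the isomorphisms $f_U\circ\delta$ and $\varphi(\delta)\circ f_U$ agree on these cohomology groups.
By Lem.~\ref{lem: unique}, they are equal, i.e., $f_U$ is $\varphi$-equivariant.
For a characteristic open subgroup $U'\leq U$ of $\Pi_X$, the map $f_{U'}$ therefore descends to an isomorphism $X_U\rightarrow Y_{\varphi(U)}$.
As pullback is injective on $\mathrm{H}^1(-,\Z_\ell)$, Lem.~\ref{lem: unique} shows that this isomorphism is $f_U$.
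By \ref{para: special}, the subgroups $U$ are cofinal.
So the $f_U$ define a $\varphi$-equivariant isomorphism between the universal covers.
It descends to an isomorphism $X\rightarrow Y$ inducing $\varphi$.
\end{proof}

\begin{cor}\label{cor: any field}
Let $X$ be a curve with a virtual supersingular factor.
Let $Y$ be a smooth projective connected curve over an algebraically closed field $K$ with $\pi_1(Y)\cong\Pi_X$.
Then $Y\cong X\otimes_kK$ for some embedding $k\hookrightarrow K$.
\end{cor}

\begin{proof}
Let $g$ be the genus of $X$.
The rank of $\Pi_X^{\rm ab}$ is $2g$ at every prime $\neq p$ and at most $g$ at $p$.
So $Y$ has genus $g$ and $K$ has characteristic $p$.
Spread $Y$ out to a smooth projective family $\mathcal{Y}\rightarrow B$, where $B/\F_p$ is smooth and connected with function field $K_0\subseteq K$.
By Thm.~\ref{thm: isom}, the absolute Galois group of $K_0$ acts outwardly on $\pi_1(Y)\cong\Pi_X$ through automorphisms of the scheme $X$.
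The resulting outer action on $\Delta_X$ factors through the quotient $\pi_1(B)$.

Let $b$ be a closed point of $B$.
Specialization identifies $\Delta_X$ with $\Delta_{\mathcal{Y}_{\bar{b}}}$, and the Frobenius element of $\mathcal{Y}_b$ becomes the image of an element of $\pi_1(B)$.
So case (ii) of Lem.~\ref{lem: criterion} applies, and $\mathcal{Y}_{\bar{b}}\cong X$ as schemes.
Thus the map from $B$ to the coarse moduli scheme of curves of genus $g$ over $\F_p$ sends every closed point to the closed point defined by $X$.
The generic point then has the same image, which is the assertion.
\end{proof}

\begin{rem}
Supersingularity enters through Prop.~\ref{prop: limit}, where $t$ has to fix the points $\iota_2(e_m'')$.
For an abelian subvariety with another slope, the unknown exponent $i_m$ would act on these points, too, and they could no longer be eliminated.
To prove Tamagawa's conjecture for all projective curves over $\bar{\F}_p$ along these lines, one would have to find, for each curve, one \'{e}tale cover with one Frobenius eigenvalue of the form $\zeta\sqrt{q}$, with $\zeta$ a root of unity.
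\end{rem}

\end{document}
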